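\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On the Distribution of the Index for the Gaussian $\beta$-Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta>0$ we obtain the complete asymptotic expansion, valid in the whole complex plane, of the generating function for the number of positive eigenvalues of the Gaussian $\beta$-ensemble. This extends the expansion of the variance found by Witte and Forrester at $\beta=2$ to all $\beta$ and all moments. The constants come from a Fisher--Hartwig formula, which we prove for any number of real root and jump singularities in the bulk. We also prove the Gaussian case of the conjectures of Smith, Le Doussal, Majumdar and Schehr on the cumulants of the number of eigenvalues in an interval.
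\end{abstract}

\maketitle

\section{Introduction}

Counting statistics of unitary ensembles can be computed very precisely, because their generating functions are determinants and often $\tau$-functions. For a general Dyson index $\beta$ no such structure is known. The leading logarithm in the variance of a count is well understood, but the terms after it depend on the log-gas at the scale of the particle spacing and are harder to reach.

Here we determine these terms for the Gaussian $\beta$-ensemble (G$\beta$E), whose eigenvalue density is proportional to
\begin{equation}\label{GbE}
 \prod_{1\le j<k\le n}|\lambda_j-\lambda_k|^\beta\,e^{-\beta n\sum_j\lambda_j^2},\qquad \beta>0 .
\end{equation}
The index $n_+$ is the number of positive eigenvalues. We write $p(n_+,n)$ for its distribution and $\Delta_n$ for its variance, and introduce
\begin{equation}
 Z_n(z):=\sum_{n_+=0}^n e^{\pi z(n_+-n/2)}p(n_+,n),\qquad \Delta_n=\pi^{-2}Z_n''(0).
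\end{equation}
Following the work of Majumdar et al.\ \cite{MNSV}, Witte and Forrester \cite{WF} used the fourth Painlev\'e equation to evaluate $\Delta_n$ at $\beta=2$, and deduced its large $n$ expansion. That expansion depends on the parity of $n$, through terms which begin at order $n^{-1}\log n$.

At $\beta=2$ the leading asymptotics of generating functions of this kind are Fisher--Hartwig formulae for Hankel determinants \cite{Kr,IK,Ch}. For general $\beta$ one has logarithmic variance bounds \cite{NV}, central limit theorems \cite{BMP}, distributional asymptotics for the characteristic polynomial \cite{LP}, and asymptotics for its even integer moments (see \cite{SF}). Smith, Le Doussal, Majumdar and Schehr \cite{SLMS} computed the constant term in the number variance for $\beta=1,2,4$. They conjectured its value, and the limits of all higher cumulants, for every $\beta$. Their prediction rests on the Fisher--Hartwig conjecture of Forrester and Frankel \cite{FF} for the circular ensemble. That conjecture was recently proved, for real and for slightly complex parameters, by Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN}. Their proof uses Verblunsky coefficients and exact multiplicative chaos identities on the circle, and it does not treat \eqref{GbE}.

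To state our results put $c=\beta/2$, $\Lambda(z)=z^2/(2\beta)$ and
\begin{equation}\label{Adef}
 \cA(\alpha,z):=\lim_{n\to\infty}n^{-(\alpha^2+z^2)/(2\beta)}\prod_{j=0}^{n-1}
 \frac{\Gamma(1+jc)\,\Gamma(1+jc+\alpha)}{\Gamma(1+jc+\frac{\alpha+iz}2)\,\Gamma(1+jc+\frac{\alpha-iz}2)},
 \qquad B(z):=\cA(0,z).
\end{equation}
The function $B$ is even and entire. Our main result, Proposition \ref{main}, is that for every $\beta>0$ and every complex $z$
\begin{equation}\label{Zexp}
 Z_n(z)\sim\sum_{m\in\Z}(-1)^{mn}B(z+2im)\,(8n)^{\Lambda(z+2im)}\sum_{j\ge0}\frac{r_j(z+2im)}{n^j}.
\end{equation}
Here $r_0=1$, $r_1(z)=(\beta-2)z^2/(4\beta^2),\dots$ are polynomials given by a finite recursion. The sum over $m$ is of the type proposed for Toeplitz determinants by Basor and Tracy \cite{BT}. The expansion of $\Delta_n$ to all orders follows (Corollary \ref{var}), and shows that the parity effect has size $n^{-2/\beta}\log n$. We also obtain a Fisher--Hartwig formula for the G$\beta$E (Proposition \ref{FH}) and the Gaussian case of the conjectures of \cite{SLMS} (Corollary \ref{cum}). We do not obtain a closed form at finite $n$ like that of \cite{WF}, and for thresholds other than the origin we do not go beyond the constant terms.

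The form of \eqref{Zexp} comes from linear recurrences in $n$. These leave one function of $z$ undetermined, which we find first by a comparison with the circular ensemble.

\section{The G$\beta$E and the circular ensemble}

The comparison uses a change of variables, in the tradition of \cite{Jo,Sh,BFG}, to remove everything but the microscopic part of each singularity. The idea of matching that part with an exactly solvable average was used at $\beta=2$ by Bourgade and Falconet \cite{BF}.

\subsection{Linear statistics}
We treat together two log-gases with density proportional to $\prod_{j<k}|\sigma(\lambda_j-\lambda_k)|^\beta e^{-\beta n\sum W(\lambda_j)}$ and equilibrium measure $d\mu=\rho\,dx$. For $\im w>0$ their data are
\[
\begin{array}{c|cccccc}
 &\sigma(x)&W(x)&\rho(x)&b(w)&h_w(x)&\cL_w(x)\\ \hline
 \text{line}&x&x^2&\frac2\pi\sqrt{1-x^2}&\sqrt{w^2-1}&(x-w)^{-1}&\log(w-x)\\[2pt]
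 \text{circle}&2\sin\frac x2&0&\frac1{2\pi}&\frac i4&\frac12\cot\frac{x-w}2&\log(1-e^{i(w-x)})
\end{array}
\]
where $\im b>0$. For real $w$, $\cL_w$ is the limit from above. Let $M=\sum_j\delta_{\lambda_j}-n\mu$. On the line we expand $u(\cos\theta)=\sum_{k\ge0}u_k\cos k\theta$ and set
\[
 Q(u,v)=\frac1{2\beta}\sum_{k\ge1}ku_kv_k,\qquad
 \fm(u)=\Big(\frac1\beta-\frac12\Big)\Big(\frac{u(1)+u(-1)}2-u_0\Big).
\]
On the circle we expand $u=\sum u_ke^{ikx}$ and set $Q(u,v)=\frac2\beta\sum|k|u_kv_{-k}$, $\fm=0$.

Fix distinct $x_1,\dots,x_R\in(-1,1)$, real numbers $\alpha_r>-1$ and $z_r$, and a real $f\in C_c^\infty(\R)$. On the circle only $R=1$, $f=0$ is needed. Put $\gamma_r=\alpha_r-iz_r$ and $F=f+\sum_r\re(\gamma_r\cL_{x_r})$. On the line this is
\begin{equation}\label{Fdef}
 F(x)=f(x)+\sum_{r=1}^R\big(\alpha_r\log|x-x_r|+\pi z_r\mathbf 1_{x>x_r}\big).
\end{equation}
Let $L$ be large, $\eta=L/n$ and $\eta_r=\eta/\rho(x_r)$. For points $y_r=x_r+O(n^{-1}\log n)$, to be chosen later, define
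\[
 \tilde F=f+\sum_r\re(\gamma_r\cL_{y_r}),\qquad g=f+\sum_r\re(\gamma_r\cL_{y_r+i\eta_r}),\qquad d(x)=\eta+\min_r|x-y_r| .
\]
In this section $n\ge n_0(L)$, and constants depend on neither $L$ nor $n$. We write $u=O_*(v)$ if $|u^{(j)}|\le Cv\,d^{-j}$ for $0\le j\le4$, and likewise in each variable for functions of two variables.

The first estimate below is the local law of \cite{BMP}. In our two models it has a short proof by their loop equation method.

\begin{lemma}\label{local}
Let $S(w)=M(h_w)$, $v=\im w$ and $q\ge1$. Then $\|S(w)\|_q\le C\sqrt q/v$ on the circle for $v\le5$, and on the line if $\re w$ lies in a fixed compact subset of $(-1,1)$ or if $v\ge n^{-1/2}$. Moreover there is a random variable $Y$ with $\E e^{Y^2/C}\le2$ such that
\begin{equation}\label{Y}
 |M(u)|\le CY\ \text{ if } u=O_*\big(\sqrt{\eta/d}\,\big),\qquad
 |M^{\otimes2}(u)|\le CY^2\ \text{ if } u=O_*\big(\eta/\sqrt{d(x)d(y)}\,\big).
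\end{equation}
\end{lemma}

\begin{proof}
Write $h=h_w$ and $D=S+4nb(w)$. Integration by parts along the vector field $(h(\lambda_j))_j$ gives, in both models,
\[
 c\,\E[GSD]=(1-c)\,\E\Big[G\sum_jh'(\lambda_j)\Big]+\E\sum_jh(\lambda_j)\partial_jG .
\]
On the line $\im D=\sum\im h(\lambda_j)+2n(v+\im b)$, and on the circle $\im D=\sum\im h(\lambda_j)+n/2$. Also $|h|\le C/v$ and $|h'|\le\im h/v$. Hence $\sum|h'(\lambda_j)|\le|D|/v$ and $\sum|hh'(\lambda_j)|\le C|D|/v^2$. Choosing $G=\bar S|S|^{2q-2}/D$ with $q$ an integer, we get
\[
 \E|S|^{2q}\le \frac Cv\E|S|^{2q-1}+\frac{Cq}{v^2}\E|S|^{2q-2}+\frac C{v^2}\E\frac{|S|^{2q-1}}{|D|}.
\]
In the first two cases of the lemma $|b|\le C\im b$, so $|S|\le C|D|$. In the third, $|D|\ge1/v$. Thus the last term is dominated by the others, and H\"older's inequality gives the first claim.

In the remaining case $|S|\le2n/v\le2/v^3$ and $d(\re w)$ is bounded below. So $\|S(x+iv)\|_q\le C\sqrt q\,d(x)^2/v^3$ whenever $0<v\le d(x)$. Extend $u$ by $\chi(v/d(x))\sum_{j\le3}(iv)^ju^{(j)}(x)/j!$, where $\chi$ is a smooth cutoff equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The Cauchy--Pompeiu formula gives the first bound in \eqref{Y} with
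\[
 Y=\int dx\int_0^{d(x)}dv\,\eta^{1/2}d(x)^{-9/2}v^3|S(x+iv)| ,
\]
and $\|Y\|_q\le C\sqrt q\int\eta^{1/2}d^{-3/2}dx\le C\sqrt q$. The second bound is the first applied in each variable.
\end{proof}

\subsection{A change of variables}
Define
\[
 \Xi\zeta(x)=\beta W'(x)\zeta(x)-\beta\int(\zeta(x)-\zeta(y))\frac{\sigma'(x-y)}{\sigma(x-y)}\,d\mu(y).
\]
Let $h^\circ_w=h_w$ on the line and $h_w^\circ=h_w-i/2$ on the circle. A direct computation gives $\Xi h_w^\circ=2\beta b(w)h^\circ_w$, plus the constant $2\beta$ on the line. Also $\partial_w\cL_w=-h_w^\circ$. Consequently $\Xi\zeta=g+\text{const}$ for
\[
 \zeta=\re\int h_w^\circ\,d\nu(w),\qquad
 d\nu=\frac1{2\beta b(w)}\Big(\sum_r\gamma_r\,dw\big|_{y_r+i[\eta_r,\infty)}+\frac2\pi\bar\partial\tilde f(w)\,d^2w\big|_{\im w>0}\Big).
\]
Here $\tilde f$ is a compactly supported extension of $f$ with $\bar\partial\tilde f$ vanishing to infinite order on $\R$. From this formula,
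\begin{equation}\label{nu}
 \int|\sigma(x-w)|^{-a}|d\nu(w)|\le C_ad(x)^{1-a}\quad(a>1),\qquad
 \zeta=O(\log n),\quad\zeta=O_*(d^{-1/2}),\quad\zeta'=O_*(d^{-1}).
\end{equation}
On the line $\Xi U_{k-1}=2\beta T_k$ for the Chebyshev polynomials, so $2\beta\zeta(\cos\theta)\sin\theta=\sum g_k\sin k\theta$. On the circle $\zeta=\frac2\beta\im(\gamma_1\cL_{y_1+i\eta_1})$. In both cases the Fourier series give, for smooth $u$ and for $y$ in the bulk,
\begin{equation}\label{ids}
 \mu(\zeta u')=Q(g,u),\qquad(1-c)\mu(\zeta')=\fm(g),\qquad
 Q\big(g,\re((\alpha-iz)\cL_y)\big)=-\frac\alpha\beta\,\Xi\zeta(y)+\pi z\rho(y)\zeta(y).
\end{equation}

For $|\varepsilon|\le1$ the map $T=\mathrm{id}+\varepsilon\zeta/n$ is a diffeomorphism, since $|\zeta'|/n\le C/L$. Let it act on all the eigenvalues. Let $J$ be its Jacobian times the ratio of the densities at $T\lambda$ and at $\lambda$, so that $\E\Phi(\lambda)=\E[\Phi(T\lambda)J]$ for every $\Phi\ge0$.

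\begin{lemma}\label{jac}
We have $\log J=-\varepsilon M(g)+\varepsilon\fm(g)-\frac12\varepsilon^2Q(g,g)+O(|\varepsilon|(1+Y^2)/L)$.
\end{lemma}

\begin{proof}
We take $\varepsilon=1$. In general $\nu$ is replaced by $\varepsilon\nu$, and each error gains a factor $|\varepsilon|$. Put
\[
 k(x,y)=\frac{\zeta(x)-\zeta(y)}{\sigma(x-y)}=-\re\int\frac{d\nu(w)}{\sigma(x-w)\sigma(y-w)} .
\]
By \eqref{nu} and H\"older's inequality with exponents $4/3$ and $4$, we have $k=O_*(\bar k)$ with $\bar k=\min(d(x),d(y))^{-1/4}\max(d(x),d(y))^{-3/4}$. Note that
\[
 \bar k\le(d(x)d(y))^{-1/2},\qquad\int\bar k^2dy\le C/d(x),\qquad\int\bar k^3dy\le C/d(x)^2 .
\]
Taylor's formula gives
\begin{equation}\label{Kexp}
 \cK(x,y):=\log\frac{\sigma(Tx-Ty)}{\sigma(x-y)}=\frac{\sigma'(x-y)k}n-\frac{k^2}{2n^2}+O_*\Big(\frac{\bar k^3}{n^3}\Big).
\end{equation}
Since $\cK(x,x)=\log T'(x)$,
\[
 \log J=c\sum_{i,j}\cK(\lambda_i,\lambda_j)+(1-c)\sum_j\log T'(\lambda_j)-\beta n\sum_j\big(W(T\lambda_j)-W(\lambda_j)\big).
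\]
Substitute $\sum\delta_{\lambda_j}=n\mu+M$. The part quadratic in $M$ is $O(Y^2/L)$ by \eqref{Y}. The linear part is $M(-\Xi\zeta+O_*(1/(nd)))=-M(g)+O(Y/L)$. The deterministic part is
\[
 n\Big[c\,\mu^{\otimes2}(\sigma'k)-\beta\mu(W'\zeta)\Big]-\frac12\Big[c\,\mu^{\otimes2}(k^2)+\beta\mu(W''\zeta^2)\Big]+(1-c)\mu(\zeta')+O(1/L).
\]
On the support of $\mu$ we have $W'(x)=\mathrm{p.v.}\int(\sigma'/\sigma)(x-y)d\mu(y)$, and also $(\sigma'/\sigma)'=-\sigma^{-2}$. After symmetrisation in $x,y$ these show that the first bracket vanishes and that the second equals $\mu(\zeta\,(\Xi\zeta)')$. Now use \eqref{ids}.
\end{proof}

\subsection{The microscopic part}
Let $X=M(\tilde F-g)=\sum_r\re\big(i\gamma_r\int_0^{\eta_r}S(y_r+iv)\,dv\big)$.

\begin{lemma}\label{mom}
There is $a_0>1$ such that $|\log\E e^{aX}|\le C\log^2L$ for $0\le a\le a_0$.
\end{lemma}

\begin{proof}
With $u=n(x-y_r)$ we have
\[
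 \int_0^{1/n}h_{y_r+iv}(x)\,dv=\frac1nh_{y_r+i/n}(x)+i\log^+\frac1{|u|}+O\Big(\frac1{1+u^2}+\frac1n\Big).
\]
Lemma \ref{local} therefore gives $X=X'-\sum_r\alpha_r\Pi_r$, where $\|X'\|_q\le C\sqrt q\log L$ and $\Pi_r=\sum_j\log^+|n(\lambda_j-y_r)|^{-1}\ge0$. By the inequalities of H\"older and Jensen, it suffices to show that $\E e^{a\sum\Pi_r}\le C_a$ for $0<a<1$.

Let $u_j=n\min_r|\lambda_j-y_r|$, and call the particle $j$ inner if $u_j<2$. Condition on the set of inner particles and on the positions of the others. Put $H=1+\sum_j\min(1,4/u_j^2)$. This is then fixed, and $\|H\|_q\le C\sqrt q$ by Lemma \ref{local}.

Let $P(u)$ be the density of one inner particle given all the others, in the variable $u=n(x-y_r)$. For $|u|<1$ compare $\log P(u)$ with its average over $[u-\epsilon,u+\epsilon]$, where $\epsilon=2^{-k}$, $k\ge1$. A particle at distance $s$ from $u$ lowers the average by at most $C\epsilon^2s^{-2}\mathbf 1_{\epsilon\le3s}$, because $\frac12\int_{-1}^1\log|1+t\tau|\,d\tau\ge-Ct^2\mathbf 1_{t\le3}$ for $t>0$. The smooth factors of $P$ lower it by $O(\epsilon^2)$. The sum of these losses over all particles and all $k$ is at most $CH$. So for some $k\le\sqrt H$ the loss is at most $C\sqrt H$, and Jensen's inequality gives $P(u)\le e^{C\sqrt H}\int_{-2}^2P$.

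Thus the integrable weight $\max(1,u_j^{-a})$ of one inner particle can be removed at the cost of a factor $C_ae^{C\sqrt H}$. There are at most $H$ inner particles, so $\E e^{a\sum\Pi_r}\le\E e^{C_aH^{3/2}}$, which is bounded.
\end{proof}

We now quote two results. First, if $y=y(n)$ stays in a compact subset of the bulk, then the point process $\{n\rho(y)(\lambda_j-y)\}$ converges in law to the $\mathrm{Sine}_\beta$ process of unit intensity. This is \cite{VV} on the line and \cite{KS} on the circle, and the two limits agree by \cite{VV2}. Second, $\mathrm{Sine}_\beta$ is mixing, hence ergodic, under translations. This is proved in \cite{AS} from the estimates of \cite{DM}. We use ergodicity only when $R\ge2$, so \eqref{Zexp} does not depend on it.

\begin{lemma}\label{lim}
For fixed $L$, $\E e^X\to\prod_re_L(\gamma_r)$ as $n\to\infty$, where the number $e_L(\gamma)>0$ is the same on the line and on the circle.
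\end{lemma}

\begin{proof}
We first show that the rescaled processes at $y_1,\dots,y_R$ are asymptotically independent. The argument is of Mermin--Wagner type, as in \cite{FP,AS}. Apply Lemma \ref{jac} with $f=0$, $\gamma_1=-i$ and the other $\gamma_r$ zero. Then $Q(g,g)=O(\log n)$. Within distance $O(1/n)$ of $y_1$ we have $\zeta=\log n/(2\beta\sqrt{1-x_1^2})+O(\log L)$, and near the other $y_r$ we have $\zeta=O(1)$.

Since $\E J=1$, Markov's inequality with $\varepsilon=\pm(\log n)^{-1/2}$ shows that $M(g)/\sqrt{\log n}$ is tight. For $\varepsilon=t/\log n$ it follows that $J\to1$ in probability, hence in $L^1$. So every joint limit of the rescaled processes is invariant under translation of the first process alone. By the ergodic theorem the first process is independent of the others. The same holds for each $r$.

Return to general $\gamma_r$. In the variable $u=n\rho(x_r)(x-y_r)$, the $r$th term of $\tilde F-g$ converges to $\re\big(\gamma_r\log\frac{i0-u}{iL-u}\big)$ in both models. Multiplying this term by $\chi(u/K)$, with $K\gg L$, changes $X$ by $O(Y\sqrt{L/K})$, by \eqref{Y}. For fixed $K$ the truncated statistics converge jointly to independent functionals of $\mathrm{Sine}_\beta$. Letting $K\to\infty$, we see that $X$ converges in law to a sum of independent variables, the $r$th of which has a law depending only on $\beta$, $L$ and $\gamma_r$. Lemma \ref{mom} gives uniform integrability.
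\end{proof}

\subsection{The Fisher--Hartwig formula}

\begin{proposition}\label{FH}
Let $F$ be given by \eqref{Fdef}, with $\alpha_r>-1$ and $z_r\in\R$. Write $x_r=\cos\theta_r$ with $0<\theta_r<\pi$, and $q_r=e^{-i\theta_r}$. For the G$\beta$E, as $n\to\infty$,
\begin{multline}\label{FHform}
 \E e^{M(F)}\sim e^{\fm(F)+\frac12Q(f,f)+Q(f,F-f)}\prod_{r=1}^R\cA(\alpha_r,z_r)\,(4n\sin^2\theta_r)^{(\alpha_r^2+z_r^2)/(2\beta)}\\
 \times\exp\Big(-\frac1{2\beta}\re\Big[\sum_{r,s}\gamma_r\gamma_s\log(1-q_rq_s)+\sum_{r\ne s}\gamma_r\bar\gamma_s\log(1-q_r\bar q_s)\Big]\Big).
\end{multline}
\end{proposition}

\begin{proof}
We work in both models, with $\varepsilon=1$. The field $\zeta$ is $O(\log n)$ and depends continuously on $(y_r)$. By Brouwer's theorem we can choose the $y_r$ so that $T(y_r)=x_r$. Then
\[
 F\circ T-\tilde F=f\circ T-f+\sum_r\alpha_r\cK(\cdot,y_r),
\]
with the additional term $-z_1(\zeta-\zeta(y_1))/(2n)$ on the circle. By \eqref{Y} and \eqref{Kexp}, $M(F\circ T)=M(\tilde F)+O(Y/L)$.

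On the line, \eqref{Kexp} also gives
\[
 n\mu(F\circ T-\tilde F)=\mu(\zeta f')+\sum_r\alpha_r\int k(x,y_r)d\mu(x)+O(1/L).
\]
Taylor expansion in the position of each singularity gives
\[
 n\mu(\tilde F-F)=\sum_r\zeta(y_r)\big(\pi z_r\rho(y_r)-\alpha_rW'(y_r)\big)+O(1/L).
\]
By \eqref{ids} the sum of these is $Q(g,\tilde F)+O(1/L)$. On the circle the same conclusion holds, because $\mu(\tilde F)=\mu(F)$ and the additional term contributes $z_1\zeta(y_1)/2=\pi z_1\rho\,\zeta(y_1)$. Lemma \ref{jac} now yields
\[
 \E e^{M(F)}=e^{\fm(g)+Q(g,\tilde F)-\frac12Q(g,g)}\,\E e^{X+\mathcal E},\qquad|\mathcal E|\le C(1+Y^2)/L .
\]

The function $a\mapsto\log\E e^{aX}$ is convex, so by Lemma \ref{mom} it has Lipschitz constant $O(\log^2L)$ near $a=1$. Also $\E e^{\sqrt L|\mathcal E|}\le C$. Apply H\"older's inequality with exponents $a$ and $\sqrt L$, first to $e^Xe^{\mathcal E}$ and then to $e^{(X+\mathcal E)/a}e^{-\mathcal E/a}$. This gives $\log\E e^{X+\mathcal E}=\log\E e^X+O(L^{-1/2}\log^2L)$. With Lemma \ref{lim} we conclude that
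\begin{equation}\label{master}
 \log\E e^{M(F)}=\fm(g)+Q(g,\tilde F)-\tfrac12Q(g,g)+\sum_r\log e_L(\gamma_r)+O(L^{-1/3})+o(1),
\end{equation}
where $o(1)$ refers to $n\to\infty$ at fixed $L$.

On the circle, Morris' integral \cite[Eq.~(3.16)]{FF} says that $\E e^{M(F)}$ equals the finite product in \eqref{Adef}, with $(\alpha,z)=(\alpha_1,z_1)$. There $Q(g,\tilde F)-\frac12Q(g,g)=\frac{|\gamma_1|^2}{2\beta}\log(2/\eta_1)+o(1)$ and $\eta_1=2\pi L/n$. Hence, for $\gamma=\alpha-iz$,
\begin{equation}\label{eL}
 \log e_L(\gamma)=\log\cA(\alpha,z)+\frac{|\gamma|^2}{2\beta}\log(\pi L)+O(L^{-1/3}).
\end{equation}

On the line put $q=w-b(w)$. Then $\cL_w(\cos\theta)=-\log(2q)-2\sum_{k\ge1}q^k\cos(k\theta)/k$, so
\[
 Q\big(\re(\gamma\cL_w),\re(\gamma'\cL_{w'})\big)=-\frac1\beta\re\big[\gamma\gamma'\log(1-qq')+\gamma\bar\gamma'\log(1-q\bar q')\big].
\]
Moving $w$ from $y_r$ to $y_r+i\eta_r$ multiplies $q$ by $1-(1+o(1))\eta_r/\sin\theta_r$. Thus the only divergent terms in $Q(g,\tilde F)-\frac12Q(g,g)$ are $\frac{|\gamma_r|^2}{2\beta}\log(2\sin\theta_r/\eta_r)$. The other terms, with $\fm(g)$, converge to the two exponents in \eqref{FHform}. Insert \eqref{eL} in \eqref{master} and note that $\pi L\cdot2\sin\theta_r/\eta_r=4n\sin^2\theta_r$. Finally let $n\to\infty$ and then $L\to\infty$.
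\end{proof}

\section{Linear recurrences for the phase}

\subsection{The Pr\"ufer phase}
Let $\mathcal J_n$ be the $n\times n$ Jacobi matrix with independent entries, standard normal $a_k$ on the diagonal and $b_k>0$ beside it, where $b_k^2$ has the Gamma law of shape $ck$. By \cite{DE}, the eigenvalues of $\mathcal J_n/(2\sqrt{cn})$ have the law \eqref{GbE}. Phases for this model were studied in \cite{VV,NV,LP}.

For a real level $E$ put $D_k=\det(E-\mathcal J_k)$, so that $D_{k+1}=(E-a_{k+1})D_k-b_k^2D_{k-1}$. Let $N_k$ be the number of eigenvalues of $\mathcal J_k$ above $E$. When $t:=k-E^2/(4c)>0$, define $\theta_k\in(0,\pi)$ and $\phi_k$ by
\[
 \cos\theta_k=\frac E{2\sqrt{ck}},\qquad(D_k,\sqrt{ck}\,D_{k-1})=\varrho_k\big(\sin\phi_k,\sin(\phi_k-\theta_k)\big),\quad\varrho_k>0,\qquad\lfloor\phi_k/\pi\rfloor=N_k .
\]
When $t\le0$ put $\theta_k=0$ if $E>0$ and $\theta_k=\pi$ if $E<0$. The centred phase is $\vartheta_k=\phi_k-\frac\pi2-\sum_{j\le k}\theta_j$.

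By interlacing, $\lfloor(\phi_{k+1}-\theta_{k+1})/\pi\rfloor=N_k$, so the increment $\delta_k=\vartheta_{k+1}-\vartheta_k$ lies in $(-\pi,\pi)$. The recurrence for $D_k$ gives
\begin{equation}\label{step}
 \phi_k+\delta_k\equiv\arg\big(\cos\phi_k-\xi_k+i\sqrt{1+1/t}\,\sin\phi_k\big),\qquad
 \xi_k=\frac{a_{k+1}\sin\phi_k+\tilde b_k\sin(\phi_k-\theta_k)}{\sqrt{ct}},
\end{equation}
where $\tilde b_k=(b_k^2-ck)/\sqrt{ck}$ has mean $0$, variance $1$ and bounded moments. Let $\cF_k$ be generated by $\mathcal J_k$. For $t\ge1$, in every $L^q$ conditionally on $\cF_k$,
\begin{equation}\label{delta}
 \delta_k=\xi_k\sin\phi_k+\Big(\xi_k^2+\frac1{2t}\Big)\sin\phi_k\cos\phi_k+O(t^{-3/2}).
\end{equation}

For the rest of this section $E=0$, so that $\theta_k=\pi/2$ and $t=k$. Define $f_k\in L^2(\R/\pi\Z)$ by $\int_0^\pi f_ku\,d\phi=\E[e^{z\vartheta_k}u(\phi_k)]$ for $\pi$-periodic $u$. This makes sense, and $f_k$ is entire in $z$. Indeed $|\vartheta_k|\le Ck$, and the ratio $D_k/D_{k-1}=-a_k-b_{k-1}^2D_{k-2}/D_{k-1}$ has density at most $C_k/(1+u^2)$ by induction, so $\phi_k$ has a bounded density. Since $n_+=\lfloor\phi_n/\pi\rfloor$,
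\begin{equation}\label{pair}
 Z_n(z)=\int_0^\pi f_n(\phi)\,e^{-z(\phi-\pi/2)}d\phi .
\end{equation}

For an increasing diffeomorphism $\mathsf g$ of $\R$ commuting with translation by $\pi$, define $U(\mathsf g)$ by
\[
 \int_0^\pi(U(\mathsf g)f)\,u\,d\phi=\int_0^\pi f(\phi)\,e^{z(\mathsf g(\phi)-\phi)}u(\mathsf g(\phi))\,d\phi .
\]
Then $U(\mathsf g\mathsf g')=U(\mathsf g)U(\mathsf g')$. With $\Theta f=f(\cdot-\pi/2)$ we have the linear recurrence
\begin{equation}\label{rec}
 f_{k+1}=\cT_kf_k,\qquad\cT_k=\Theta\,\E\,U(\mathsf g_k).
\end{equation}
By \eqref{step}, $\mathsf g_k(\phi)=\phi+\delta_k$ lifts the projective action on $(\cos\phi,\sin\phi)$ of
\[
 G_k=\begin{pmatrix}b_k^2/(ck)&-a_{k+1}/\sqrt{ck}\\0&\sqrt{1+1/k}\end{pmatrix}.
\]

The moments of $G_k-I$ have expansions in integer powers of $1/k$, and its absolute moments of order $j$ are $O(k^{-j/2})$. The event $\|G_k-I\|>\frac12$ has exponentially small probability, and $\|G_k\|\,\|G_k^{-1}\|$ has bounded moments for large $k$. Taylor expansion about $G_k=I$ therefore gives, for $z$ bounded,
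\begin{equation}\label{norm}
 \E\|U(\mathsf g_k)f\|^2=\int_0^\pi|f|^2\,\E\frac{e^{2\delta_k\re z}}{\mathsf g_k'}\,d\phi\le(1+C/k)\|f\|^2 .
\end{equation}
For a trigonometric polynomial $f$ it also gives an expansion $\E U(\mathsf g_k)f\sim f+\sum_{j\ge1}k^{-j}L_jf$ in $L^2$. Each $L_jf$ is a trigonometric polynomial whose coefficients are polynomials in $z$ and $1/c$.

Write $\hat f(l)=\int_0^\pi fe^{2il\phi}d\phi$ and $z_l=z+2il$. Since
\[
 \E e^{z\delta_k}=1+\frac1k\Big[z\Big(\frac1c+\frac12\Big)\sin\phi\cos\phi+\frac{z^2\sin^2\phi}{2c}\Big]+O(k^{-2}),
\]
we have, for each fixed $l$ and all $f\in L^2$,
\begin{equation}\label{four}
 (-1)^l\,\widehat{\cT_kf}(l)=\hat f(l)+\frac1k\Big[\Lambda(z_l)\hat f(l)-\sum_\pm\frac{z_l(z_l\pm i(2+c))}{8c}\hat f(l\pm1)\Big]+O(k^{-2}\|f\|).
\end{equation}

\subsection{Formal solutions}
We seek a formal solution $k^{\Lambda(z)}\sum_{j\ge0}k^{-j}e_j(z;\phi)$ of \eqref{rec}, with $e_0=1/\pi$ and each $e_j$ a trigonometric polynomial. The terms of relative order $k^{-j}$ give
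\[
 (1-\Theta)e_j+(\Lambda(z)-j+1-\Theta L_1)e_{j-1}=\text{terms in }e_0,\dots,e_{j-2}.
\]
The odd Fourier modes of this equation determine the odd modes of $e_j$. By \eqref{four}, the even modes of the next equation then determine $\hat e_j(l)$ for even $l$, after division by
\begin{equation}\label{div}
 \Lambda(z)-j-\Lambda(z_l)=\frac{l(l-iz)}c-j .
\end{equation}
For $j=0$ these conditions hold. For $j\ge1$ the divisor vanishes only if $l\ne0$ and $z=i(cj/l-l)$. So the $e_j$ are uniquely defined and rational in $z$, and any poles lie on $i\R$. We put
\begin{equation}\label{rdef}
 r_j(z)=\sum_l\frac z{z+2il}\,\hat e_j(z;l).
\end{equation}

The first step can be done by hand. In the variable $\mathsf x=\cot\phi$, with $\mathsf D=\mathsf x\partial_{\mathsf x}$, the operator $u\mapsto\E\,u\circ\mathsf g_k$ has the formal expansion
\[
 \frac{\Gamma(ck+\mathsf D)}{\Gamma(ck)\,(c\sqrt{k(k+1)})^{\mathsf D}}\,\exp\frac{\partial_{\mathsf x}^2}{2c(k+1)} .
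\]
Applying it to $e^{z_l\phi}$ and keeping terms to order $k^{-2}$, one finds that the nonzero modes of $e_1$ are
\[
 \hat e_1(0)=-\frac{(4+c)z^2}{32c^2},\qquad\hat e_1(\pm1)=\frac{(z\pm2i)(z\mp ic)}{16c},\qquad\hat e_1(\pm2)=\frac{(z\pm2i)(z\pm4i)}{64c}.
\]
Hence $r_1(z)=(\beta-2)z^2/(4\beta^2)$.

\subsection{The complete expansion}
To pass from formal to true solutions we must show that high modes are damped.

\begin{lemma}\label{damp}
Let $z$ lie in a bounded set. For every $K$ there are $l_0$ and $C$ such that, for large $k$ and all $f\in L^2$,
\[
 \|\cT_{k+1}\cT_kf\|^2\le\Big(1-\frac Kk\Big)\|f\|^2+\frac Ck\sum_{|l|\le l_0}|\hat f(l)|^2 .
\]
\end{lemma}

\begin{proof}
We have $\cT_{k+1}\cT_k=\E U(\mathsf g)$, where $\mathsf g$ lifts the product of $G_k$ with the lower triangular matrix obtained by conjugating $G_{k+1}$ by a quarter turn. Put $\bar f=\E U(\mathsf g)f$ and $V=\E\|U(\mathsf g)f-\bar f\|^2$. By \eqref{norm}, $\|\bar f\|^2\le(1+C/k)\|f\|^2-V$.

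Fix $\tilde b_{k+1}\in[-1,1]$. By the Gauss decomposition, $k^{-1/2}(a_{k+1},\tilde b_k,a_{k+2})$ are smooth coordinates for $\mathsf g$ near the identity of $PSL_2(\R)$. The densities of $a_{k+1},\tilde b_k,a_{k+2}$ are bounded below on bounded sets for large $k$. So the law of $\mathsf g$ dominates a fixed multiple of normalised Haar measure on the ball $\mathcal B$ of radius $k^{-1/2}$ about the identity.

Let $\mathsf r_\tau$ be translation by $\tau$, where $|\tau|\le\epsilon k^{-1/2}$ and $\epsilon$ is a small constant. For $\mathsf g'$ in the ball of half the radius we have $\mathsf g'\mathsf r_\tau\in\mathcal B$ and
\[
 \|U(\mathsf r_\tau)f-f\|\le2\|U(\mathsf g'\mathsf r_\tau)f-\bar f\|+2\|U(\mathsf g')f-\bar f\| .
\]
Squaring and integrating over $\mathsf g'$ gives $\|U(\mathsf r_\tau)f-f\|^2\le CV$. The operator $U(\mathsf r_\tau)$ multiplies $\hat f(l)$ by $e^{z_l\tau}$. If $|l|>l_0$, with $l_0$ large and $k\ge l_0^2$, the average of $|e^{z_l\tau}-1|^2$ over $\tau$ is at least $l_0^2/(Ck)$. Hence $V\ge l_0^2(Ck)^{-1}\sum_{|l|>l_0}|\hat f(l)|^2$ with $C$ independent of $l_0$, and the lemma follows.
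\end{proof}

\begin{proposition}\label{main}
Let $\beta>0$. The $r_j$ defined by \eqref{rdef} are polynomials, with $r_j(0)=0$ for $j\ge1$. For every $N$ and every compact subset of $\mathbb C$, if $J$ is large enough then, uniformly on that set,
\[
 Z_n(z)=\sum_{|m|\le J}(-1)^{mn}B(z+2im)\,(8n)^{\Lambda(z+2im)}\sum_{j=0}^J\frac{r_j(z+2im)}{n^j}+O(n^{-N}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: expansion of $f_k$.} Fix $N$ and a large disc for $z$. Multiplication by $(-1)^{m(k+1)}e^{-2im\phi}$ turns solutions of \eqref{rec} with parameter $z_m$ into solutions with parameter $z$. So, for $J$ large, the functions
\[
 \Phi^m_k=(-1)^{m(k+1)}e^{-2im\phi}\,k^{\Lambda(z_m)}\sum_{j=0}^Jk^{-j}e_j(z_m;\phi)
\]
satisfy \eqref{rec} up to $O(k^{-N-2})$ in $L^2$. Only finitely many $m$ have $\re\Lambda(z_m)>-N-1$ somewhere in the disc. Let $z_*$ be a point of the disc which is not one of the finitely many poles of these $\Phi^m$. We claim that, uniformly near $z_*$,
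\begin{equation}\label{fexp}
 \Big\|f_k-\sum_mA_m(z)\Phi_k^m\Big\|=O(k^{-N}),
\end{equation}
where the sum is finite and the $A_m$ are holomorphic.

Suppose that $d_k$ is holomorphic in $z$, satisfies \eqref{rec} up to $O(k^{-N-2})$, and has $\|d_k\|=O(k^a)$ with $a\ge-N$. By \eqref{norm} this holds for $d_k=f_k$ and some $a$. Put $v_k(l)=(-1)^{l(k+1)}\hat d_k(l)$. By \eqref{four}, $v_{k+1}(l)-v_k(l)=O(k^{a-1})$, and the terms coupling $l$ to $l\pm1$ carry the sign $(-1)^k$. They cancel over two steps, leaving
\[
 v_{k+2}(l)=\big(1+2\Lambda(z_l)/k\big)v_k(l)+O(k^{a-2}).
\]
If $\re\Lambda(z_l)\le a-\frac34$ at $z_*$, summation gives $v_k(l)=O(k^{a-1/2})$ near $z_*$. For each of the finitely many other $l$ it gives $v_k(l)=A\,k^{\Lambda(z_l)}+O(k^{a-1})$ with $A$ holomorphic. The constant $A$ is the same for even and odd $k$, by the one-step bound.

Subtract the corresponding terms $A\Phi^l_k$ from $d_k$. The new sequence $d'_k$ satisfies the same hypotheses, and each of its Fourier coefficients is $O(k^{a-1/2})$. Lemma \ref{damp} gives
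\[
 \|d'_{k+2}\|^2\le\big(1-(K-1)/k\big)\|d'_k\|^2+O(k^{2a-2}).
\]
Taking $K$ large, we get $\|d_k'\|=O(k^{a-1/2})$. Finitely many repetitions prove \eqref{fexp}.

\emph{Step 2: the coefficients.} If $\re z\ne0$, the numbers $\Lambda(z_m)$ have distinct imaginary parts. For $\re\Lambda(z_m)>-N$, the value $A_m(z)$ is then uniquely determined as the coefficient of $k^{\Lambda(z_m)}$ in the expansion of $(-1)^{m(k+1)}\hat f_k(m)=\E e^{z_m\vartheta_k}$. As $N$ is arbitrary, we may take $A_m(z)=A(z_m)$ for a single function $A$, holomorphic off $i\R$.

Put $H(z)=\sinh(\pi z/2)/(\pi z/2)$. By \eqref{rdef}, the contribution of $\Phi_n^m$ to \eqref{pair} is
\begin{equation}\label{contr}
 (-1)^{mn}A(z_m)H(z_m)\,n^{\Lambda(z_m)}\sum_{j\le J}r_j(z_m)n^{-j}.
\end{equation}
For real $z\neq0$ the term $m=0$ dominates. Proposition \ref{FH} with $R=1$, $x_1=\alpha_1=0$ and $f=0$ gives $Z_n(z)\sim B(z)(8n)^{\Lambda(z)}$. By the identity theorem $A=8^{\Lambda}B/H$ on both half-planes, and by continuity $A_m(z)=A(z_m)$ also near imaginary $z_*$. Now $H$ is the factor $j=0$ in \eqref{Adef}. So $A$ is entire, and its zeros are the points $\pm2i(q+j'c)$ with integers $q,j'\ge1$.

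\emph{Step 3: absence of poles.} First let $c$ be irrational, and suppose that $j$ is the least index for which $e_j$ has a pole. By \eqref{div} the pole is simple and lies at $z_*=i(cj/l-l)$ for some $l\ne0$. The coefficients of $1$ and $c$ here have opposite signs, so $A(z_*)\ne0$. Moreover
\[
 \Lambda(z_*+2im)-\Lambda(z_*)=-m(m-l)/c-mj/l
\]
is an integer only for $m=0$ and $m=l$.

Integrate \eqref{fexp}, with $N$ large, over a small circle about $z_*$. The entire function $f_k$ contributes zero. The sum contributes real powers of $k$ times polynomials in $\log k$, and along even $k$ the coefficient of each power above $k^{-N}$ must vanish. The power $k^{\Lambda(z_*)-j}$ arises only from the term $e_j$ of $\Phi^0$ and the term $e_0$ of $\Phi^l$, and the latter is holomorphic. Hence $A(z_*)\operatorname{Res}_{z_*}e_j=0$, a contradiction.

So each division by \eqref{div} is exact for irrational $c$. By induction on $j$ the dividend is a polynomial in $z$ with coefficients continuous in $c$, so the division is exact for all $c>0$. Thus the $e_j$ are polynomials in $z$, and Step 1 applies at every $z_*$.

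Finally, at $z=-2il$ the $l$th mode of \eqref{rec} reads exactly $\hat f_{k+1}(l)=(-1)^l\hat f_k(l)$. A formal series in negative powers of $k$ can satisfy this only if it vanishes. Since $\Lambda(-2il)=-2l^2/\beta$, we get $\hat e_j(-2il;l)=0$ unless $j=l=0$. Therefore $r_j$ is a polynomial, and $r_j(0)=0$ for $j\ge1$. The proposition follows from \eqref{pair}, \eqref{fexp} and \eqref{contr}.
\end{proof}

\section{Several thresholds}

Let $\mathcal N_r$ be the number of eigenvalues of \eqref{GbE} above $x_r=\cos\theta_r$. For $z\in\mathbb C^R$ put
\[
 Z_n(z;x)=\E\exp\sum_r\pi z_r\big(\mathcal N_r-n\mu([x_r,1])\big).
\]
Proposition \ref{FH} gives its asymptotics for real $z$, which is not enough to give the cumulants. We therefore prove a bound for complex $z$. An oscillatory corrector like the one below, combined with holomorphic continuation, is used on the circle in \cite{CMNN}.

Take the levels $E_r=2x_r\sqrt{cn}$, and attach an index $r$ to the quantities of Section 3.1. Thus $t_r=k-nx_r^2$. Put $\omega_{r,k}=t_r\sin\theta_{r,k}=t_r^{3/2}k^{-1/2}$. Comparison with an integral gives $\sum_{k\le n}\theta_{r,k}=\pi n\mu([x_r,1])+O(1)$.

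\begin{lemma}\label{corr}
Consider any subset of the thresholds, and let $t$ and $\omega$ be the least of their $t_r$ and $\omega_{r,k}$. For $\omega\ge1$, $k<n$ and $|\re z|\le1$ there are trigonometric polynomials $V_k=O((1+|z|^2)/\omega)$ and numbers $\bar P_k(z)$ such that
\begin{equation}\label{one}
 \E\big[e^{z\cdot\delta_k}(1+V_{k+1}(\phi_{k+1}))\,\big|\,\cF_k\big]=e^{\bar P_k(z)}(1+V_k(\phi_k))+O\big((1+|z|)^6t^{-1}\omega^{-1/2}\big).
\end{equation}
They are real for real $z$. Moreover $\re\bar P_k(z)\le\bar P_k(\re z)$, and
\begin{equation}\label{Psum}
 \sum_{k'\le k<k''}\bar P_k(z)=\sum_r\Lambda(z_r)\log\frac{\omega_{r,k''}}{\omega_{r,k'}}+O(|z|+|z|^2).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $k$ from $\theta_{r,k}$ and $\phi_{r,k}$. By \eqref{delta}, $\E[e^{z\cdot\delta_k}|\cF_k]=1+P_k(\phi)+O((1+|z|)^3t^{-3/2})$, where
\begin{gather*}
 P_k=\sum_rz_r\Big(C_{rr}+\frac1{2t_r}\Big)\sin\phi_r\cos\phi_r+\frac12\sum_{r,s}z_rz_sC_{rs}\sin\phi_r\sin\phi_s,\\
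 C_{rs}=\frac{\sin\phi_r\sin\phi_s+\sin(\phi_r-\theta_r)\sin(\phi_s-\theta_s)}{c\sqrt{t_rt_s}} .
\end{gather*}
Let $\bar P_k$ be the mean of $P_k$ over $\phi$, namely
\[
 \bar P_k=\sum_r\Big[-\frac{z_r\sin2\theta_r}{8ct_r}+\frac{z_r^2}{8c}\Big(\frac3{t_r}-\frac1k\Big)\Big]+\sum_{r<s}z_rz_s\frac{1+\cos\theta_r\cos\theta_s}{4c\sqrt{t_rt_s}} .
\]
Its quadratic part is an average of covariance forms, which gives the inequality. The terms in $z_r^2$ give the logarithms in \eqref{Psum}. The linear terms vanish if $x_r=0$ and are $O((nt_r)^{-1/2})$ otherwise. The cross terms are $O((nt)^{-1/2})$ if $|x_r|\ne|x_s|$, and equal $z_rz_s/(4ck)$ if $x_r=-x_s$. All of these have bounded sums.

The nonconstant harmonics $p_le^{2il\cdot\phi}$ of $P_k$ have $l\cdot\phi=\pm\phi_r$ or $\pm\phi_r\pm\phi_s$. If $x_r=-x_s$, which includes the case $r=s$, $x_r=0$, the coefficient of $e^{\pm2i(\phi_r+\phi_s)}$ contains the factor $1+e^{\mp i(\theta_r+\theta_s)}=0$. For all the other harmonics $|1-e^{2il\cdot\theta}|\ge C^{-1}\min_r\sin\theta_r$. This follows from
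\[
 |\sin2\theta_r|\ge2|x_r|\sin\theta_r,\qquad\sin(\theta_r+\theta_s)\sin(\theta_r-\theta_s)=(x_s^2-x_r^2)n/k .
\]
So we may define $V_k=\sum_{l\ne0}p_le^{2il\cdot\phi}/(1-e^{2il\cdot\theta})$. It has the stated size and satisfies $V_k(\phi)-V_k(\phi+\theta)=P_k-\bar P_k$.

From $k$ to $k+1$ the angles change by $O(t^{-1}\min_r\sin\theta_r)$, so the coefficients of $V_k$ change by $O((1+|z|^2)/(t\omega))$. The conditional mean and variance of $\delta_k$ are $O(1/t)$. Hence the left side of \eqref{one} equals $1+P_k(\phi)+V_k(\phi+\theta)=1+\bar P_k+V_k(\phi)$ up to the stated error, since $\omega\le t$. This proves \eqref{one}.
\end{proof}

\begin{proposition}\label{cplx}
Uniformly for $z$ in a complex neighbourhood of $0$,
\[
 Z_n(z;x)\sim\prod_re^{(\frac1\beta-\frac12)(\frac\pi2-\theta_r)z_r}B(z_r)\,(8n\sin^3\theta_r)^{\Lambda(z_r)}
 \prod_{r<s}\bigg|\frac{\sin\frac12(\theta_r+\theta_s)}{\sin\frac12(\theta_r-\theta_s)}\bigg|^{z_rz_s/\beta}.
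\]
\end{proposition}

\begin{proof}
For real $z$ this is \eqref{FHform}. By Montel's theorem and the identity theorem it suffices to prove, for small complex $z$, that
\begin{equation}\label{goal}
 |Z_n(z;x)|\le C\big|n^{\sum\Lambda(z_r)}\big| .
\end{equation}
To each threshold attach the window of indices $k\ge1$ with $-2n^{2/3}<t_r\le n^{2/3}$. Two windows coincide if $x_r=-x_s$, and otherwise are at distance of order $n$. After its window ends we have $\omega_{r,k}\ge C^{-1}n^{1/2}$, and at its end $\omega_{r,k}\le Cn^{2/3}$. When $x_r\ne0$ we also consider the truncated matrix, in which all rows and columns with index below the window are replaced by zero. We describe the case $x_r>0$; the case $x_r<0$ is symmetric.

\emph{Step 1: real moments.} Take one threshold and real $|z|\le1$. Let $k_*$ be the first index with $\omega_k\ge K$, where $K$ is a large constant. The errors in \eqref{one} are summable from $k_*$ on, so
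\[
 \E[e^{z(\vartheta_k-\vartheta_{k_*})}|\cF_{k_*}]\asymp\omega_k^{\Lambda(z)}\qquad(k_*\le k\le n).
\]
Taking $k=n$ and comparing with Proposition \ref{FH} shows that $\E e^{z\vartheta_{k_*}}=O(1)$. Now $\vartheta_{k_*}=\pi N_{k_*}+O(1)$, and truncation cannot increase $N_{k_*}$, by interlacing. Hence for both matrices
\begin{equation}\label{apri}
 \E e^{z\vartheta_k}\le C\omega_k^{\Lambda(z)}\qquad(k_*\le k\le n).
\end{equation}
The same bound holds when $x_r=0$, since then $k_*=O(1)$. Joint moments will be bounded by \eqref{apri} and H\"older's inequality.

\emph{Step 2: truncation.} Let $k_1=\lfloor nx_r^2-n^{2/3}\rfloor$. Outside an event of probability smaller than any power of $n$, we have $|a_k|\le n^{1/10}$ and $|b_k^2-ck|\le n^{3/5}$ for $k\le k_1$. The ratios $s_k=D_k/D_{k-1}$ obey $s_{k+1}=E_r-a_{k+1}-b_k^2/s_k$. For $k<k_1$ this map preserves $[E_r/2,\infty)$ and contracts it by a factor $1-C^{-1}n^{-1/3}$. So both matrices have $N_{k_1}=0$, and their values of $s_{k_1}$ differ by $O(e^{-n^{1/4}})$.

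This discrepancy is equivalent to a shift of $a_{k_1+1}$ by a comparable amount. Given the other entries, $N_n$ has at most one jump as a function of this Gaussian variable. So the two final counts agree outside an event of probability smaller than any power of $n$. By \eqref{apri} and the Cauchy--Schwarz inequality, we may compute each $\mathcal N_r$ from its own truncated matrix, and we do so from now on.

\emph{Step 3: inside a window.} Let $\vartheta^+$ be the vector of the one or two centred phases belonging to a window, evaluated at its end, and let $\omega^+$ be their common value of $\omega$ there. Then $\vartheta^+$ is independent of the entries preceding the window. For small complex $z$, \eqref{one}--\eqref{apri} show that
\[
 \E\big[e^{z\cdot\vartheta_k}(1+V_k)\big]\exp\Big(-\sum_{k_*\le j<k}\bar P_j(z)\Big)
\]
is bounded at $k=k_*$ and has summable increments $O(t^{-1}\omega^{-1/2+C|z|^2})$. The term containing $V_k$ is $O(\omega^{-1+C|z|^2})$. Therefore
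\begin{equation}\label{win}
 \big|\E e^{z\cdot\vartheta^+}\big|\le C\big|(\omega^+)^{\sum\Lambda(z_r)}\big| ,
\end{equation}
where the sum runs over the thresholds of the window.

\emph{Step 4: between windows.} Now let $\re z$ be small and $\im z$ arbitrary. On a stretch of indices between consecutive windows, or after the last one, apply \eqref{one} to the phases whose windows have ended. The conditional expectation of $e^{z\cdot\sum\delta_k}$ over the stretch is
\[
 \exp\Big(\sum_k\bar P_k(z)\Big)+O\big((1+|z|)^6n^{-1/4+C|\re z|^2}\big).
\]
Across a later window these phases have $t_r\asymp n$, so their centred increments are $O(n^{-1/6})$ in $L^2$ by \eqref{delta}. Discarding those increments costs $O(|z|n^{-1/6+C|\re z|^2})$. Conditioning backwards from $k=n$, we obtain
\[
 \E e^{z\cdot\vartheta_n}=\exp\Big(\sum_{\text{stretches}}\sum_k\bar P_k(z)\Big)\prod_{\text{windows}}\E e^{z\cdot\vartheta^+}+O\big((1+|z|)^6n^{-1/8}\big).
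\]
For small $z$, \eqref{Psum} and \eqref{win} give $|\E e^{z\cdot\vartheta_n}|\le C|n^{\sum\Lambda(z_r)}|$. For $m\in\Z^R\setminus\{0\}$, \eqref{Psum} and \eqref{apri}, together with $\omega_{r,n}/\omega^+\ge C^{-1}n^{1/3}$, give
\begin{equation}\label{modes}
 \big|\E e^{z\cdot\vartheta_n+2im\cdot\phi_n}\big|\le C|m|^6n^{-\epsilon},
\end{equation}
with $\epsilon>0$ independent of $m$ and of small $z$.

\emph{Step 5: from phases to counts.} Up to a bounded deterministic factor, $Z_n(z;x)=\E[e^{z\cdot\vartheta_n}h(\phi_n)]$. Here $h=\prod_re^{-z_r\{\phi_r\}}$, and $\{\cdot\}$ is the residue in $[0,\pi)$. Replace $h$ by its Fej\'er mean of order $K=n^{\epsilon'}$, with $\epsilon'$ small compared with $\epsilon$. The error is $O(K^{-1/2})$ unless some $\phi_{r,n}$ is within $K^{-1/2}$ of $\pi\Z$. That event has probability $O(K^{-1/2})$, by \eqref{modes} at $z=0$ and the Erd\H os--Tur\'an inequality. So the replacement costs $O(K^{-1/4}n^{C|z|^2})$. By \eqref{modes} the nonconstant harmonics contribute $O(K^{R+6}n^{-\epsilon})$. Both errors are smaller than the right side of \eqref{goal} when $|z|$ is small enough, and the constant harmonic obeys \eqref{goal} by Step 4.
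\end{proof}

\section{Asymptotics as $n\to\infty$}

Let $\psi$ be the digamma function and $\gamma_E$ Euler's constant. From \eqref{Adef},
\[
 \kappa_\beta:=\beta B''(0)=\lim_{n\to\infty}\Big(c\sum_{j=0}^{n-1}\psi'(1+jc)-\log n\Big)
 =\gamma_E+\log c+\sum_{q\ge1}\Big(\frac{\psi'(q/c)}c-\frac1q\Big).
\]
For the last equality, truncate the double series $c\sum_{j\ge0,q\ge1}(q+jc)^{-2}$ to $j<n$ and to $q\le cn$ respectively. Each of the two regions in which the truncations differ contributes $\log2$ in the limit.

\begin{corollary}\label{var}
For every $\beta>0$ the variance of the index has the complete asymptotic expansion
\[
 \Delta_n\sim\frac{\log8n+\kappa_\beta}{\beta\pi^2}+\frac{\beta-2}{2\beta^2\pi^2n}+\sum_{j\ge2}\frac{r_j''(0)}{\pi^2n^j}
 +\sum_{m\ge1}\sum_{j\ge0}(-1)^{mn}\frac{u_{mj}\log n+v_{mj}}{n^{j+2m^2/\beta}},
\]
with constants $u_{mj},v_{mj}$ depending only on $\beta$. The term $m=1$, $j=0$ is
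\[
 -(-1)^n\frac{4\,\Gamma(1+2/\beta)}{\beta\pi^2(8n)^{2/\beta}}\Big(\log8n+\frac\beta4+\frac{\gamma_E-\psi(1+2/\beta)}2\Big).
\]
\end{corollary}

\begin{proof}
By Cauchy's formula the expansion in Proposition \ref{main} may be differentiated twice at $z=0$. The terms with $m=0$ give the nonoscillating part. Since $B(2im)=0$ for $m\ne0$, no squared logarithm occurs. For the last claim write $B=H\tilde B$, with $H$ as in \eqref{contr}. Then $H(z+2i)=-z/(z+2i)+O(z^3)$, and \eqref{Adef} gives
\[
 \tilde B(2i)=\Gamma(1+1/c),\qquad\frac{\tilde B'(2i)}{\tilde B(2i)}=\frac i{2c}\big(\gamma_E-\psi(1+1/c)\big).
\]
Insert these in the second derivative of $B(z+2i)(8n)^{\Lambda(z+2i)}$. The term $m=-1$ contributes equally, as $B$ is even.
\end{proof}

\begin{remark}
At $\beta=2$ we have $\kappa_2=1+\gamma_E$, and Corollary \ref{var} begins
\[
 \Delta_n=\frac{\log8n+\gamma_E+1}{2\pi^2}-(-1)^n\frac{\log8n+\gamma_E}{4\pi^2n}+O(n^{-2}\log n).
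\]
This agrees with the expansions for $n=2k$ and $n=2k+1$ in the arXiv version of \cite{WF}, once $\log8k$ there is corrected to $\log16k$. The exact value $\Delta_{20}=0.32988\ldots$ listed in \cite{WF} confirms the correction: the two terms above give $0.32986$.
\end{remark}

\begin{corollary}\label{cum}
Let $\beta>0$ and let $x_r=\cos\theta_r$ be distinct points of $(-1,1)$. Then
\[
 \beta\pi^2\operatorname{Var}\mathcal N_r=\log(8n\sin^3\theta_r)+\kappa_\beta+o(1),\qquad
 \beta\pi^2\operatorname{Cov}(\mathcal N_r,\mathcal N_s)\to\log\bigg|\frac{\sin\frac12(\theta_r+\theta_s)}{\sin\frac12(\theta_r-\theta_s)}\bigg|\quad(r\ne s).
\]
For $p\ge2$ the cumulant of $\mathcal N_r$ of order $2p$ converges to
\[
 \frac{2(-1)^{p+1}(2p-1)!}{(2\pi)^{2p}}\sum_{j\ge0}\sum_{q\ge1}\frac1{(q+j\beta/2)^{2p}} .
\]
All other joint cumulants of order at least three tend to zero.
\end{corollary}

\begin{proof}
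Take logarithms in Proposition \ref{cplx} and differentiate at $z=0$, using \eqref{Adef} for the derivatives of $\log B$.
\end{proof}

Applied to $\mathcal N_1$ and to $\mathcal N_1-\mathcal N_2$, this gives the formulae conjectured in \cite{SLMS} for half-lines and intervals in the G$\beta$E. The constant $c_\beta$ of that work is $\kappa_\beta+\log2$. We end with the distribution of the index itself.

\begin{corollary}
Let $\beta>0$. Uniformly for integers $n_+$ with $u=n_+-n/2=O(\log n)$,
\[
 p(n_+,n)=\sqrt{\frac{\beta\pi}{2\log8n}}\;B\Big(\frac{\beta\pi u}{\log8n}\Big)\exp\Big(-\frac{\beta\pi^2u^2}{2\log8n}\Big)\Big(1+O\Big(\frac1{\log n}\Big)\Big).
\]
\end{corollary}

\begin{proof}
Put $z_*=\beta\pi u/\log8n$. Fourier inversion gives $p(n_+,n)=\frac12\int_{-1}^1Z_n(z_*+i\tau)e^{-\pi u(z_*+i\tau)}d\tau$. On this segment Proposition \ref{main} gives $Z_n(z)=B(z)(8n)^{\Lambda(z)}+O(n^{\Lambda(z_*)-\epsilon})$, with $\epsilon=\min(1,1/(2\beta))$. Since $B>0$ on $\R$, Laplace's method at $\tau=0$ gives the result.
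\end{proof}

\end{document}
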